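\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\newtheorem{thmI}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\qbar}{\overline{\mathbb{Q}}}
\newcommand{\mc}{\mathcal}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{[\![#1]\!]}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Laurent series in two variables over function fields]{The Diophantine dimension of Laurent series fields in two variables over function fields}
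\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a nontrivial zero. We show that the fraction field of $k\pow{x,y}$ is $C_{i+2}$ when $k$ is a function field in $i$ variables, or an $i$-fold iterated Laurent series field, over an algebraically closed field of characteristic $0$. The forms may have arbitrary singularities. The proof rests on a refinement of the Tsen--Lang theorem: the points which it provides can be found on one fixed rationally connected variety. For forms of a given degree, we also obtain a result in large positive characteristic.

\medskip\noindent
{\sc Classification (MSC 2020):} 11E76, 12J10, 13J05, 14G05, 14M22
\end{abstract}

\maketitle

\section{Introduction}

The idea of measuring a field by the number of variables that forces a form to have a zero goes back to Emil Artin and Chiungtze Tsen in the 1930s \cite{Tse36}. It received its present shape in 1952 in Serge Lang's thesis \cite{Lan52}. For $i\in\nat$, a field is called $C_i$ if, for every $d\geq 1$, every form of degree $d$ in more than $d^i$ variables over this field has a nontrivial zero. The least such $i$ is the \emph{Diophantine dimension} of the field.

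Most examples come from three transfer theorems. Let $k$ be a $C_i$ field.
\begin{itemize}
\item Every algebraic extension of $k$ is $C_i$.
\item The rational function field $k(t)$ is $C_{i+1}$.
\item The Laurent series field $k\lau{t}$ is $C_{i+1}$.
\end{itemize}
The first two are due to Lang \cite{Lan52} and Masayoshi Nagata \cite{Nag57}, and the third to Marvin Greenberg \cite{Gre66}.

It is an old question whether this list extends to power series in several variables. We write $k\lau{x,y}$ for the fraction field of $k\pow{x,y}$. This field is much smaller than $k\lau{x}\lau{y}$, and the three theorems give no bound on its Diophantine dimension. The expected bound is $i+2$.

Several results support this. Choi, Dai, Lam and Reznick proved the expected bound for diagonal forms over $\cc\lau{x,y}$, using Weierstrass preparation \cite{CDLR82}. Quadratic forms over finite extensions of $\cc\lau{x,y}$ were treated by Colliot-Th\'el\`ene, Ojanguren and Parimala \cite{CTOP02}, and for more general residue fields by Harbater, Hartmann and Krashen \cite{HHK15}. Izquierdo obtained a partial result for $\cc\lau{x,y}$ on the related conjecture of Kato and Kuzumaki \cite{Izq18}. For henselian valued fields, new transfer principles were recently found by Gambardella and Kartas \cite{GK26}.

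We treat forms of all degrees, singular or not, and we allow residue fields of any Diophantine dimension. Call a field a \emph{tower of height $i$} if it is obtained from an algebraically closed field in $i$ steps, each of which replaces a field $F$ by $F(t)$ or by $F\lau{t}$. Every function field in $i$ variables over an algebraically closed field is a finite extension of such a tower.

\begin{thmI}[Theorem \ref{T:main}]\label{I:main}
Let $k$ be a finite extension of a tower of height $i$ and of characteristic $0$. Then $k\lau{x,y}$ is $C_{i+2}$.
\end{thmI}

A form over $k\pow{x,y}$ can be approximated by forms over $k\pow{x}[y]$, and these have zeros by the transfer theorems. However, the zeros become more complicated as the approximation improves, so Hensel's Lemma does not carry them back to the given form. In Section~\ref{S:patch} we overcome this for smooth rationally connected varieties. There we combine field patching \cite{HH10} with the technique of removing obstructions by attaching rational curves, which comes from \cite{KMM92} and \cite{GHS03}.

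For a singular form, the zeros of the approximations might all lie on a stratum which is not rationally connected. Our second theorem deals with this difficulty.

\begin{thmI}[Theorem \ref{T:RC}]\label{I:RC}
Let $E$ be a field containing $\qbar$, let $m\geq1$, and let $X\subseteq\pp^{n-1}_E$ be a hypersurface of degree $d$ with $n>d^m$. There exist a smooth projective rationally connected $E$-variety $Z$ and a morphism $Z\to X$ such that $Z(F)\neq\emptyset$ for every tower $F$ of height $m$ containing $E$.
\end{thmI}

For $m=1$ this follows from work of Hogadi and Xu \cite{HX09}, which refines Koll\'ar's proof of Ax's conjecture \cite{Kol07}, together with \cite{GHS03}. For $m\geq2$, rational connectedness no longer guarantees points, and $Z$ has to be chosen with care. We take a minimal subvariety on which the Tsen--Lang theorem remains true \emph{with a linear bound on the degrees of the solutions}. The closest earlier result in this direction is the converse theorem of Graber, Harris, Mazur and Starr for families over curves \cite{GHMS05}. From it we borrow the idea of degenerating test curves and using the rigidity of their lifts.

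Section~\ref{S:can} provides a criterion for a morphism to projective space to be birational. Section~\ref{S:Tsen} introduces families with linear degree bounds, and Section~\ref{S:min} shows that the minimal ones are rationally connected. Theorems~\ref{I:main} and \ref{I:RC} are proved in Section~\ref{S:main}. The construction involves only finitely many varieties for each degree, so it can be reduced modulo large primes. This is done in Section~\ref{S:p}.

\begin{thmI}[Theorem \ref{T:p}]
For $d\geq1$ and $i\in\nat$ there exists $p_0$ with the following property. If $k$ is a tower of height $i$ and of characteristic $p\geq p_0$, then every form of degree $d$ in more than $d^{i+2}$ variables over $k\lau{x,y}$ has a nontrivial zero.
\end{thmI}

We do not settle the question for an arbitrary $C_i$ field $k$, in particular not for finite fields, nor for power series in three or more variables.

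\section{Rational curves and the relative canonical class}\label{S:can}

In this section the ground field is algebraically closed of characteristic $0$. We may enlarge it and assume it to be uncountable. Our reference for free and very free curves and for rational connectedness is \cite{Kol96}.

Let $M\geq1$ and let $p:Y\to\pp^M$ be a surjective morphism from a smooth projective variety. Let $L$ denote the pullback of the hyperplane class, and set
$$D_Y=K_Y+(M+1)L.$$
A curve in $Y$ is \emph{vertical} if $p$ contracts it. We call $p$ \emph{uniruled} if a general point of $Y$ lies on a vertical rational curve. If $p$ is not uniruled, then the vertical rational curves of bounded degree lie in a proper closed subset of $Y$.

We use the following known facts.
\begin{enumerate}[$(a)$]
\item If $p$ is not uniruled, then $D_Y$ is pseudo-effective. Indeed, $D_Y$ is the sum of an effective divisor and the canonical class of the foliation defined by $p$. If the canonical class of a foliation is not pseudo-effective, then a general point lies on a rational curve tangent to the foliation, by \cite[Theorem 0.2]{BDPP13} and \cite[Theorem 1.1]{CP19}.
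\item Let $D$ be a pseudo-effective divisor such that $h^0(jD+A)$ is bounded in $j\in\nat$ for every ample divisor $A$. Then $D$ is numerically equivalent to an effective $\mathbb{R}$-divisor \cite[V.1.12]{Nak04}.
\item One has $H^l(\pp^M,(p_*\omega_Y)(j))=0$ for $l,j>0$, and $H^l(\pp^M,p_*\omega_Y)$ is a direct summand of $H^l(Y,\omega_Y)$ for all $l$ \cite{Kol86}.
\end{enumerate}

\begin{lem}\label{L:eff}
Assume that $Y$ is rationally connected, $p_*\omega_Y\neq0$ and $p$ is not birational. Then $D_Y-L$ is linearly equivalent to an effective divisor.
\end{lem}
\begin{proof}
If $\dim Y>M$, set $\mc E=p_*\omega_Y$. In this case $H^M(Y,\omega_Y)=0$, because $Y$ is rationally connected. If $\dim Y=M$, use the trace to write $p_*\omega_Y=\omega_{\pp^M}\oplus\mc E$. In this case the first summand accounts for the one-dimensional space $H^M(Y,\omega_Y)$.

In both cases $\mc E\neq0$, and $(c)$ yields $H^l(\mc E(M-l))=0$ for $1\leq l\leq M$. By Castelnuovo--Mumford regularity, $\mc E(M)$ is globally generated. Hence $K_Y+ML=D_Y-L$ has a nonzero section.
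\end{proof}

\begin{lem}\label{L:veryfree}
Assume that $p$ is not uniruled and that $Y$ contains a very free rational curve $C$ with $D_Y\cdot C\leq0$. Then $p$ is birational.
\end{lem}
\begin{proof}
By $(a)$, the divisor $D_Y$ is pseudo-effective, so $D_Y\cdot C=0$. Fix a point $z\in C$ and an ample divisor $A$. The deformations of $C$ through $z$ cover a dense subset of $Y$. Hence no member of $|jD_Y+A|$ has multiplicity greater than $A\cdot C$ at $z$, and so $h^0(jD_Y+A)$ is bounded.

By $(b)$, the divisor $D_Y$ is numerically equivalent to an effective $\mathbb{R}$-divisor. The coefficients of the latter solve a rational linear system, so they can be chosen rational. As $Y$ is rationally connected, numerical and linear equivalence agree. Thus $jD_Y\sim N$ for some $j\geq1$ and some effective divisor $N$. Since $N\cdot C=0$, we may move $C$ so that it misses $N$.

Extracting a $j$th root of an equation of $N$ and resolving singularities, we obtain a smooth projective variety $Y'$ and a morphism $Y'\to Y$ which is finite \'etale over $Y\smallsetminus N$ and such that the pullback of $D_Y$ has a nonzero section. Then $D_{Y'}$ has a nonzero section, so the direct image of $\omega_{Y'}$ on $\pp^M$ is nonzero. The curve $C$ lifts to a very free curve $C'$ with $D_{Y'}\cdot C'=0$. In particular $Y'$ is rationally connected and $L\cdot C'>0$. Therefore $D_{Y'}-L$ is negative on the free curve $C'$. By Lemma~\ref{L:eff}, the morphism $Y'\to\pp^M$ is birational, and then so is $p$.
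\end{proof}

By a \emph{lifted line} we mean a morphism $f$ from $\pp^1$ to the source of $p$ such that $p\circ f$ is an isomorphism onto a line.

\begin{prop}\label{P:birational}
Let $B$ be a smooth projective rationally connected variety, and let $p:B\to\pp^M$ be surjective and not uniruled. Assume that, for some $\kappa$, the points $(f(0),p(f(\infty)))$ are dense in $B\times\pp^M$ as $f$ runs over the lifted lines of degree at most $\kappa$. Then $p$ is birational.
\end{prop}
\begin{proof}
Some component of the space of lifted lines dominates $B\times\pp^M$. Its dimension is at least $\dim B+M+1$, since one can rescale the coordinate on $\pp^1$. Its general member $C$ is free, so this dimension equals $\dim B-K_B\cdot C$. Thus $D_B\cdot C\leq0$.

Let $\mc R$ be the set of all free rational curves $C$ on $B$ with $D_B\cdot C\leq 0$. We form the quotient of $B$ by $\mc R$ in the usual way; compare \cite[IV.4]{Kol96}. For a very general $z\in B$, choose an irreducible component $V$ of the space of curves in $\mc R$ through $z$ such that the closure $Y_z$ of its locus has maximal dimension.

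Let $C\in V$, and let $C'\in\mc R$ meet $C$. The union of $C$ and $C'$ gives a smooth point of the stack of stable maps through $z$. The general member of the component through this point lies in $\mc R$. As $C'$ is free, it can follow every small deformation of $C$. The closure of the locus of that component therefore contains $Y_z$ and $C'$. By maximality, $C'\subseteq Y_z$.

It follows that $Y_z$ is uniquely determined by $z$, that it dominates $\pp^M$, and that $Y_{z'}=Y_z$ for very general $z'\in Y_z$. Hence the $Y_z$ are the closures of the very general fibres of a dominant rational map $q:B\dashrightarrow H$.

Resolve $q$ by a modification which is an isomorphism outside a subset of codimension at least $2$ in $B$, and let $Y$ be the fibre corresponding to $z$. A general member of $V$ avoids that subset \cite[II.3.7]{Kol96}. It gives a curve $C\subseteq Y$ with $D_Y\cdot C\leq0$. This curve is very free on $Y$, because its deformations through $z$ are dense in $Y$. As $z$ lies on no vertical rational curve, $Y\to\pp^M$ is not uniruled. By Lemma~\ref{L:veryfree}, it is birational.

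Consequently $(q,p):B\dashrightarrow H\times\pp^M$ is birational, and the general fibre of $p$ is birational to $H$. Now $H$ is rationally connected, being dominated by $B$. Since $p$ is not uniruled, $H$ is a point.
\end{proof}

\section{Tsen families}\label{S:Tsen}

Let $k_0$ be an algebraically closed field and $m\in\nat$. Let $e=(e_1,\dots,e_m)$ be a tuple of positive integers. A \emph{vector of size $e$} is a nonzero tuple of polynomials in $u_1,\dots,u_m$ which have degree less than $e_j$ in $u_j$ for all $j$. Its coefficients may lie in any algebraically closed extension of $k_0$. We call it \emph{generic} if they are algebraically independent over $k_0$. Divisibility of sizes is understood componentwise.

Let $W\subseteq\pp^N\times\pp^M$ be a closed subset, where $M\geq1$. A \emph{lift} of a vector $\gamma$ with $M+1$ entries is a vector $\xi$ with $N+1$ entries such that $(\xi,\gamma)$ is a point of $W$ over the field of rational functions in $u_1,\dots,u_m$. For an integer $C\geq 1$, we call $W$ \emph{$(C,e)$-liftable} if every $\gamma$ of size $e$ has a lift of size $Ce$. We call $W$ a \emph{Tsen family of order $m$} if there exists $C$ such that $W$ is $(C,e)$-liftable for all $e$.

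\begin{rem}\label{R:basic}
The pairs $(\xi,\gamma)$ of given sizes form a closed subset of a product of two projective spaces. Hence $W$ is $(C,e)$-liftable as soon as one generic $\gamma$ of size $e$ has a lift of size $Ce$. In this case some irreducible component of $W$ is $(C,e)$-liftable.

A morphism from a locally closed subset of $\pp^N\times\pp^M$ to a projective space is given by finitely many tuples of bihomogeneous polynomials, so it increases sizes by a bounded factor. In particular, the image of a Tsen family under a morphism over $\pp^M$ is again a Tsen family.
\end{rem}

\begin{prop}\label{P:tower}
Let $W$ be a Tsen family of order $m$ and $F$ a tower of height $m$ containing $k_0$. Then $W(F)\to\pp^M(F)$ is surjective.
\end{prop}
\begin{proof}
For $m=0$ this is the definition. Let $m\geq1$, let $C$ be a constant for $W$, and let $F'$ be a tower of height $m-1$. For an integer $e_m$, consider the pairs $(\xi,\gamma)$ in the single variable $u_m$ where $\gamma$ has size $e_m$ and $\xi$ is a lift of size $Ce_m$. They form a Tsen family of order $m-1$ over the projective space of all $\gamma$. By induction this proves the statement for $F=F'(t)$.

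Now let $\gamma\in\pp^M(F'\pow{t})$. Approximating $\gamma$ by polynomials, we see that the fibre of $W$ over $\gamma$ has a point modulo every power of $t$. By Greenberg's theorem \cite{Gre66}, it has a point over $F'\pow{t}$.
\end{proof}

From now on let $m\geq1$ and assume that $k_0$ has characteristic $0$. For an algebraically closed extension $\Omega$ of $k_0$, let $\Omega'$ be the algebraic closure of $\Omega\lau{\eps}$, with its natural valuation. For $J\geq1$, set $e^{(J)}=(Je_1,e_2,\dots,e_m)$.

\begin{lem}\label{L:interpolation}
Let $\gamma_1,\dots,\gamma_J$ be vectors of size $e$ over $\Omega$. There is a vector $\Gamma$ of size $e^{(J)}$ over $\Omega'$ with the following properties.
\begin{enumerate}[$(i)$]
\item If all the coefficients of $\gamma_1,\dots,\gamma_J$ are algebraically independent over $k_0$, then $\Gamma$ is generic.
\item Every lift $\xi$ of $\Gamma$ over $\Omega'$ of size $Ce^{(J)}$ specialises to lifts $\xi_1,\dots,\xi_J$ of $\gamma_1,\dots,\gamma_J$ with $\sum_j\deg_{u_1}\xi_j<JCe_1$ and with $\deg_{u_l}\xi_j<Ce_l$ for $l\geq2$.
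\end{enumerate}
\end{lem}
\begin{proof}
Choose distinct $a_1,\dots,a_J\in k_0$. Define $\Gamma$ by Hermite interpolation:
$$\Gamma\equiv\eps^{e_1-1}\gamma_j\bigl(\tfrac{u_1-a_j}{\eps},u_2,\dots,u_m\bigr)\mod (u_1-a_j)^{e_1}\qquad(1\leq j\leq J).$$
The map $(\gamma_j)_j\mapsto\Gamma$ is a linear isomorphism defined over $k_0(\eps)$, which gives $(i)$. The coefficients of $\Gamma$ are integral, so $\eps^{1-e_1}\Gamma(a_j+\eps u_1,u_2,\dots,u_m)$ reduces to $\gamma_j$.

Scale $\xi(a_j+\eps u_1,u_2,\dots,u_m)$ so that it is integral with nonzero reduction $\xi_j$. Then $\xi_j$ is a lift of $\gamma_j$. View $\xi$ as a tuple of polynomials in $u_1$ by expanding it in $u_2,\dots,u_m$, and take a general $k_0$-linear combination of these polynomials. It has exactly $\deg_{u_1}\xi_j$ roots in the disc $|u_1-a_j|\leq|\eps|$. The discs are disjoint, and $(ii)$ follows.
\end{proof}

\begin{cor}\label{C:mono}
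If $W$ is $(C,e')$-liftable and $e$ divides $e'$, then $W$ is $(C,e)$-liftable.
\end{cor}
\begin{proof}
Apply Lemma~\ref{L:interpolation} with $\gamma_1=\dots=\gamma_J$ to each variable in turn.
\end{proof}

\section{Minimal Tsen families}\label{S:min}

We keep the order $m\geq1$ fixed, and $k_0$ still has characteristic $0$. A Tsen family is \emph{minimal} if no proper closed subset of it is a Tsen family. Every Tsen family contains a minimal one. A minimal one is irreducible: some component is $(C,e)$-liftable for infinitely many sizes $e=(j!,\dots,j!)$, and hence for all sizes by Corollary~\ref{C:mono}.

The point of the next lemma is that $e_0$ does not depend on $Z'$.

\begin{lem}\label{L:avoid}
Let $Z$ be a minimal Tsen family. There exist a constant $C$ and a size $e_0$ with the following property. For every proper closed subset $Z'\subset Z$ and every size $e$, there is a $(C,e)$-liftable closed subset $W\subseteq Z$ such that $W\cap Z'$ is not $(2C,e_0)$-liftable.

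In particular, if $e_0$ divides $e$, then a generic vector of size $e$ has a lift of size $Ce$ in $Z\smallsetminus Z'$.
\end{lem}
\begin{proof}
Let $r$ be the least integer for which there exists $C$ such that, for every $e$, some closed subset of $Z$ of dimension at most $r$ is $(C,e)$-liftable. Fix such a $C$. By the choice of $r$, there is a size $e_0$ such that no closed subset of $Z$ of dimension less than $r$ is $(2C,e_0)$-liftable.

As $Z$ is minimal, $Z'$ fails to be $(C,e')$-liftable for some $e'$. Let $e''$ be a common multiple of $e$ and $e'$. Choose an irreducible $(C,e'')$-liftable closed subset $W\subseteq Z$ with $\dim W\leq r$. By Corollary~\ref{C:mono}, the set $W$ is $(C,e)$-liftable and is not contained in $Z'$. Hence $\dim(W\cap Z')<r$, which proves the first statement. The second follows from Corollary~\ref{C:mono} and Remark~\ref{R:basic}.
\end{proof}

\begin{cor}\label{C:bir}
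Let $Z$ be a minimal Tsen family and $\widetilde Z\to Z$ a birational morphism of projective varieties. Then $\widetilde Z$ is a minimal Tsen family.
\end{cor}
\begin{proof}
By Lemma~\ref{L:avoid}, generic vectors of sufficiently divisible size $e$ have lifts of size $Ce$ in the open set on which the inverse map is defined. So $\widetilde Z$ is a Tsen family, by Remark~\ref{R:basic} and Corollary~\ref{C:mono}. It is minimal because its proper closed subsets map to proper closed subsets of $Z$.
\end{proof}

\begin{prop}\label{P:total}
A smooth minimal Tsen family $Z$ is a rationally connected variety.
\end{prop}
\begin{proof}
By Corollary~\ref{C:bir}, we may assume that the maximal rationally connected fibration of $Z$ is a morphism $\rho:Z\to H$ onto a projective variety. By \cite{GHS03}, the variety $H$ is not uniruled. Let $C$ and $e_0$ be as in Lemma~\ref{L:avoid}. For a size $e$, let $H_e$ be the set of all $h\in H$ such that $\rho^{-1}(h)$ is $(2C,e)$-liftable. This is a closed subset of $H$. We claim that it is nonempty when $e_0$ divides $e$.

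Set $J=2\dim H+2$. Take $\gamma_1,\dots,\gamma_J$ of size $e$ with algebraically independent coefficients, and let $\Gamma$ be as in Lemma~\ref{L:interpolation}. There is a bound $\kappa$ such that, for every lift $\xi$ of size $Ce^{(J)}$, the map $\rho\circ\xi$ has degree at most $\kappa$ in each variable separately. The rational curves of degree at most $\kappa$ on $H$ lie in a proper closed subset $H'$. By Lemma~\ref{L:avoid}, the vector $\Gamma$ has a lift $\xi$ of size $Ce^{(J)}$ outside $\rho^{-1}(H')$. Then $\rho\circ\xi$ is constant in each variable, so it is a point of $H(\Omega')$. Let $h\in H(\Omega)$ be its reduction.

The lifts $\xi_1,\dots,\xi_J$ all lie in $\rho^{-1}(h)$. More than $\dim H$ of them have size $2Ce$. The transcendence degree of $k_0(h)/k_0$ is at most $\dim H$, so for one of these indices $j$ the vector $\gamma_j$ is still generic over $k_0(h)$. Hence $h\in H_e(\Omega)$, which proves the claim.

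By Corollary~\ref{C:mono}, we have $H_{e'}\subseteq H_e$ whenever $e$ divides $e'$. As $H$ is noetherian, the sets $H_e$ have a common point $h\in H(k_0)$. Then $\rho^{-1}(h)$ is a Tsen family. By minimality it equals $Z$, so $H$ is a point.
\end{proof}

\begin{thm}\label{T:minimal}
Let $Z$ be a smooth minimal Tsen family. Then the general fibre of $Z\to\pp^M$ is rationally connected.
\end{thm}
\begin{proof}
Consider the maximal rationally connected fibration of $Z$ relative to $\pp^M$; see \cite[IV.5]{Kol96}. By Corollary~\ref{C:bir}, we may assume that it is given by morphisms $Z\to B$ and $p:B\to\pp^M$ with $B$ smooth and projective. By \cite{GHS03}, the morphism $p$ is not uniruled. By Proposition~\ref{P:total}, the variety $B$ is rationally connected. We have to show that $p$ is birational, and we do so by verifying the hypothesis of Proposition~\ref{P:birational}.

Let $C$ and $e_0$ be as in Lemma~\ref{L:avoid}. Set $J=\dim B+1$ and fix a multiple $e$ of $e_0$ whose first entry exceeds $J$. Fix $\kappa$ such that every lift of size $2Ce$ of a vector of size $2e$ induces a map to $B$ of degree at most $\kappa$ in $u_1$.

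Suppose that the points $(f(0),p(f(\infty)))$, for the lifted lines $f$ of degree at most $\kappa$, lie in a proper closed subset $\Sigma$ of $B\times\pp^M$. Choose a proper closed subset $B'\subset B$ which contains all vertical rational curves of degree at most $\kappa$ and all points $b$ with $\{b\}\times\pp^M\subseteq\Sigma$. Let $Z'\subset Z$ be its preimage. Lemma~\ref{L:avoid} and Corollary~\ref{C:mono} give a $(C,2e)$-liftable closed subset $W\subseteq Z$ such that $W\cap Z'$ is not $(2C,e)$-liftable.

Take a vector $\gamma$ of size $e$, scalars $a_1,\dots,a_J$ and constant vectors $v_1,\dots,v_J$, all of whose coefficients are algebraically independent over $k_0$. Consider
$$\Gamma=\gamma+\sum_{j=1}^J\frac{\eps\,v_j}{u_1-a_j}.$$
After clearing denominators, $\Gamma$ has size $2e$. So it has a lift $\xi$ in $W$ of size $2Ce$, defined over $\Omega\lau{\eps^{1/l}}$ for some $l$. The reduction $\xi_0$ of $\xi$ is a lift of $\gamma$ in $W$. As $\gamma$ is generic, $\xi_0$ does not lie in $Z'$.

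We now regard $u_2,\dots,u_m$ as constants. Let $F_0$ be the field generated over $k_0$ by them and by the coefficients of $\gamma$. Then $\gamma$ is a morphism $\pp^1\to\pp^M$ over $F_0$. Further, $\xi_0$ induces a morphism $\beta:\pp^1\to B$ of degree at most $\kappa$, with $p\circ\beta=\gamma$ and with image not contained in $B'$.

The field of definition $F_0(\beta)$ of $\beta$ has transcendence degree at most $\dim B$ over $F_0$. Otherwise, $\beta$ would be the generic member of a family of lifts of $\gamma$ of dimension greater than $\dim B$. This would contain a one-dimensional family of lifts taking a fixed value outside $B'$ at a fixed point of $\pp^1$. By bend-and-break \cite[Proposition 3.1 and its proof]{Deb01}, this value would lie on a vertical rational curve of degree at most $\kappa$, contrary to the choice of $B'$.

Hence, for some $j$, the pair $(a_j,v_j)$ is still generic over $F_0(\beta)$. Set $b=\beta(a_j)$. Then $b\notin B'$, and consequently $(b,v_j)\notin\Sigma$.

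On the other hand, $\Gamma$ is a morphism on the model of $\pp^1$ obtained by blowing up the ideals $(\eps,u_1-a_1),\dots,(\eps,u_1-a_J)$. It maps the $j$th exceptional curve isomorphically onto the line through $\gamma(a_j)$ and $v_j$. Blow up further, until the map to $B$ induced by $\xi$ is a morphism. The special fibre is then a tree of rational curves of total degree at most $\kappa$, and the new components have vertical images. As $b\notin B'$, the chain which joins the main component to the $j$th exceptional curve is contracted to $b$. So this exceptional curve is a lifted line through $b$, and $(b,v_j)\in\Sigma$. This is a contradiction.
\end{proof}

\section{Rationally connected varieties over $k\lau{x,y}$}\label{S:patch}

In this section $k_0$ is a field of any characteristic. Let $\Delta$ be a nonzero polynomial on $\af^M$, and let $S\subseteq\af^M$ be the complement of its zero set. Let $Z\subseteq\pp^N\times S$ be a closed subscheme which is smooth over $S$, with separably rationally connected fibres of dimension $s$. We show that the existence of a point over $k\lau{x,y}$ on a fibre $Z_h$ is stable under perturbations of $h$ whose size does not depend on that point.

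Let $Z_0,\dots,Z_N$ be the standard affine charts of $Z$, each closed in $\af^N\times S$. The \emph{coordinates} of a point of $Z_j$ are its $N$ fibre coordinates, its $M$ base coordinates and the value of $1/\Delta$. A \emph{frame} at a point $z$ is an $s$-tuple of free morphisms from $\pp^1$ to the fibre through $z$ which send $0$ to $z$ and whose derivatives $v_1,\dots,v_s$ at $0$ are linearly independent. The frames at points of $Z_j$ form a scheme which is smooth over $Z_j$.

\begin{lem}\label{L:frames}
There exist $c_0\in\nat$ and, for each $j$, a finite disjoint union $\mc H_j$ of affine open subschemes of the scheme of frames on $Z_j$, with chosen affine coordinates, such that the following holds.

Let $\mc O\supseteq k_0$ be a henselian discrete valuation ring. Let $z$ be a point of $Z_j$ over its fraction field with fibre and base coordinates in $\mc O$. Let $\delta\in\Delta(z)\mc O$ be a nonzero nonunit. Then $z$ lifts to a point of $\mc H_j$ with coordinates in $\delta^{-c_0}\mc O$.
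\end{lem}
\begin{proof}
Fix $j$ and cover the scheme of frames by a sequence of affine open subschemes. Suppose that, for every $c_0$, the statement fails for $c_0$ and the first $c_0$ of these subschemes. Let $(\mc O,z,\delta)$ be a nonprincipal ultraproduct of counterexamples.

Then $V=\mc O[1/\delta]$ is a henselian valuation ring and $z\in Z_j(V)$. As $\delta$ is a nonunit of $\mc O$, the residue field of $V$ carries a nontrivial henselian valuation. Hence it is a large field. Over a large field, every rational point of a smooth projective separably rationally connected variety lies on a very free curve defined over that field, by a theorem of Koll\'ar \cite{Kol99}. Deforming such a curve, we obtain a frame at the reduction of $z$. By smoothness it lifts to $V$. The lift lies in one of our affine open subschemes, and its coordinates lie in $\delta^{-c_0}\mc O$ for some $c_0\in\nat$. This contradicts \L o\'s's theorem.
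\end{proof}

On each chart $Z_j$, fix an idempotent $N\times N$-matrix $\pi$ of regular functions whose image is the tangent bundle of $Z_j$ relative to $S$. In formulas, a point of $Z_j$ stands for the vector of its fibre coordinates.

\begin{lem}\label{L:series}
There exists $a\geq1$ with the following properties. Let $\mc O\supseteq k_0$ be a domain which is $\delta$-adically complete, where $\delta\neq 0$. Let $z$ be a point of $Z_j$ with coordinates in $\delta^{-1}\mc O$, lying over $h'\in S$.
\begin{enumerate}[$(a)$]
\item The entries of $\pi(z)$ lie in $\delta^{-a}\mc O$. If two points of one fibre have fibre and base coordinates congruent to those of $z$ modulo $\delta^a$, and $\pi(z)$ annihilates their difference, then they are equal.
\item There is a power series $\Phi(w,\eta)$ with constant term $z$, with linear term $\pi(z)w$ in $w$, and whose coefficients in each degree $l\geq1$ lie in $\delta^{-al}\mc O$, such that $\Phi(w,\eta)$ is a point of $Z_{h'+\eta}$ for all $w\in\delta^{a+1}\mc O^N$ and $\eta\in\delta^{a+1}\mc O^M$.
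\item Assume that $z$ lifts to a frame in $\mc H_j$ with coordinates in $\delta^{-c_0}\mc O$. Then $v_1,\dots,v_s\in\delta^{-a}\mc O^N$, and every vector in $\mc O^N$ tangent to $Z_{h'}$ at $z$ lies in $\sum_i\delta^{-a}\mc Ov_i$. For $1\leq i\leq s$ and $w,\eta$ as in $(b)$, there is a morphism $f_{i,w,\eta}:\pp^1\to Z_{h'+\eta}$ over the fraction field of $\mc O$ with the following property. For $u\in\delta^{a+1}\mc O$, the point $f_{i,w,\eta}(u)$ is given by a power series in $(w,\eta,u)$ as in $(b)$, whose linear term in $(w,u)$ is $\pi(z)w+uv_i$.
\end{enumerate}
These constructions are compatible with extensions of $\mc O$.
\end{lem}
\begin{proof}
A fixed regular function takes a value in $\delta^{-a}\mc O$ once $a$ is large. This gives the bounds on $\pi(z)$, on the $v_i$ and on their dual basis.

Let $G$ be the Jacobian matrix of a set of equations of $Z_j$ with respect to the fibre coordinates. It has constant rank and its kernel is the image of $\pi$. So $1-\pi=QG$ for some matrix $Q$ of regular functions. By Taylor's formula, the difference $w$ of two points as in $(a)$ satisfies $w=Q(z)G(z)w=\delta Aw$ for some matrix $A$ over $\mc O$, provided that $a$ is large. Hence $w=0$.

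Consider the map which sends a pair $(z,z')$ of points of $Z_j$ to $z$, the tangent vector $\pi(z)(z'-z)$ and the difference $\eta$ of the base coordinates. It is \'etale along the diagonal. Inverting it and evaluating at $\pi(z)w$ gives a series $\Phi(w,\eta)$ with entries in the henselization of $k_0[Z_j][w,\eta]$ along $(w,\eta)$. Smooth morphisms have the lifting property for henselian pairs \cite{Elk73}, so $\Phi$ lifts to a similar series on $\mc H_j$. The $i$th curve of the frame so obtained is $f_{i,w,\eta}$, and we expand it in $u$.

It remains to bound the coefficients. Let $\Lambda$ be a finitely generated $k_0$-algebra and $t$ a tuple of variables. An element of the henselization of $\Lambda[t]$ along $(t)$ without constant term is an entry of the solution $\varphi$ of a system $\varphi=\sum_i t_iG_i(t,\varphi)$, where the $G_i$ are tuples of polynomials over $\Lambda$. By induction on $l$, its coefficients in degree $l$ are polynomials of degree $O(l)$ in fixed generators of $\Lambda$. This gives the required bounds, and with them the convergence of all substitutions.
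\end{proof}

\begin{thm}\label{T:stable}
There exists $c\geq1$ with the following property. Let $k/k_0$ be a field extension, $R=k\pow{x,y}$ and $K=k\lau{x,y}$. Let $h,h'\in R^M\cap S(K)$, and let $\delta\in\Delta(h')R$ be a nonzero nonunit such that $h\equiv h'\bmod\delta^c$. If $Z_{h'}(K)\neq\emptyset$, then $Z_h(K)\neq\emptyset$.
\end{thm}
\begin{proof}
Let $a$ be as in Lemma~\ref{L:series} and set $c=14a$. Let $\mfm$ be the maximal ideal of $R$. Fix $z\in Z_{h'}(K)$ and set $\eta=h-h'$.

\smallskip
$(1)$ \emph{The patches.} Let $Y\to\operatorname{Spec}R$ be a nontrivial sequence of blow-ups at closed points such that $z$ extends to a morphism $Y\to\pp^N$. Let $Y_0$ be the scheme-theoretic closed fibre.

Consider a finite set $\mc P$ of closed points which meets every component of $Y_0$ and contains all points where two components meet. For $P\in\mc P$, let $\widehat R_P$ be the completed local ring of $Y$. For a component $U$ of $Y_0\smallsetminus\mc P$, let $\widehat R_U$ be the ring of functions on the formal completion of $Y$ along $U$. For a branch $\wp$ at $P$ of the closure of $U$, let $\widehat R_\wp$ be the completed localisation of $\widehat R_P$ at the corresponding prime of height one. It is a discrete valuation ring containing $\widehat R_P$ and $\widehat R_U$. Denote the fraction fields by $F_P$, $F_U$ and $F_\wp$.

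The field $K$ is the inverse limit of this system of fields; compare \cite[Section 3]{HHK15}. Indeed, for a compatible family of elements, the ideals of denominators glue to a coherent sheaf on the formal completion of $Y$, and Grothendieck's existence theorem applies. It therefore suffices to find points $z_P\in Z_h(F_P)$ and $z_U\in Z_h(F_U)$ which agree on all branches.

\smallskip
$(2)$ \emph{A lattice of tangent vectors.} Let $\mc T\subseteq z^*T_{\pp^N}$ be the coherent sheaf of those vectors which are tangent to $Z_{h'}$. For each component of $Y_0$, choose a standard chart of $\pp^N$ containing the image of its generic point, and apply Lemma~\ref{L:frames} to the henselization of the local ring of $Y$ at this point. We obtain a frame, whose derivatives $v_1,\dots,v_s$ span a lattice between $\delta^a\mc T$ and $\delta^{-a}\mc T$. Let $\Lambda_0$ be the subsheaf of $\delta^{-a}\mc T$ of those sections which lie in this lattice for every component. It is coherent. Set $\Lambda=\delta^{7a}\Lambda_0$.

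Choose $\mc P$ so large that, for each $U$, the image of $U$ lies in the chosen chart, the frame has coordinates in $\delta^{-c_0}\widehat R_U$, and $v_1,\dots,v_s$ form a basis of $\Lambda_0\otimes\widehat R_U$. Then choose $s$ distinct closed points $P_1,\dots,P_s$ on each $U$ and add them to $\mc P$. We call these points \emph{special}. At a special point $P$ the frame has coordinates in $\delta^{-c_0}\widehat R_P$, and we fix a local parameter $g_P$ which restricts to a uniformiser of the component through $P$.

\smallskip
$(3)$ \emph{The linear problem.} For $n\in\nat$, consider the $\mfm$-adically complete $R$-modules
$$\mc M=\prod_U(\Lambda\otimes\widehat R_U)\times\prod_P(\Lambda\otimes\widehat R_P)\times\prod_{P\text{ special}}g_P^{-n}\delta^{7a}\widehat R_P,\qquad\mc N=\prod_\wp(\Lambda\otimes\widehat R_\wp).$$
Write the elements of $\mc M$ as $\mu=(w_U,w_P,u_P)$. Define $\mc L:\mc M\to\mc N$ on a branch $\wp$ of $U$ at $P$ by
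$$\mc L(\mu)_\wp=\begin{cases}w_P+u_Pv_i-w_U&\text{if $P=P_i$ is special,}\\ w_P-w_U&\text{otherwise.}\end{cases}$$
We claim that $\mc L$ is surjective for large $n$. It suffices to check this modulo $\mfm$. Without the terms $u_P$, the cokernel modulo $\mfm$ is $H^1(Y_0,\Lambda/\mfm\Lambda)$, which has finite dimension over $k$. Hence it suffices to show that each element of $\mc N/\mfm\mc N$ is in the image for some $n$.

Write its entries on the branches of $U$ as $\sum_i b_{\wp,i}\,\delta^{7a}v_i$. The closure of $U$ becomes affine when $P_i$ is removed. By strong approximation on this affine curve, with its nonreduced structure, there is an element of $\widehat R_U/\mfm\widehat R_U$ which is arbitrarily close to $b_{\wp,i}$ on all branches of $U$ except the one at $P_i$. We use these elements as the coefficients of $-w_U$. The small errors can be absorbed in the $w_P$, because the image of $\Lambda\otimes\widehat R_P$ modulo $\mfm$ is open in the product over the branches at $P$. What remains is a multiple of $v_i$ on the branch at each $P_i$. It has the form $u_{P_i}v_i$ for large $n$, because $\widehat R_\wp$ and $\widehat R_{P_i}[1/g_{P_i}]$ agree modulo $\mfm$. This proves the claim. We fix such an $n$.

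\smallskip
$(4)$ \emph{The nonlinear problem.} To $\mu\in\mc M$ we attach points of $Z_h$ by Lemma~\ref{L:series}. We set $z_U=\Phi(w_U,\eta)$. If $P$ is not special, we set $z_P=\Phi(w_P,\eta)$, using a chart which contains the image of $P$. If $P=P_i$ is special, we set $z_P=f_{i,w_P,\eta}(u_P)$. This is a point over $F_P$ although $u_P$ has a pole, since $f_{i,w_P,\eta}$ is defined on all of $\pp^1$. On the branch at $P$ we have $u_P\in\delta^{7a}\widehat R_\wp$, so there $z_P$ is given by the series from Lemma~\ref{L:series}~$(c)$.

On a branch $\wp$ of $U$ at $P$, we work in the chart chosen for $U$ and set
$$\mc F(\mu)_\wp=\pi(z)(z_P-z_U).$$
A change of chart is given near $z$ by power series over $\widehat R_\wp$. The entries of $w_U$, $w_P$ and $u_P$ are divisible by $\delta^{6a}$ in $\widehat R_\wp$, and those of $\eta$ by $\delta^{14a}$. Hence all terms of $z_P-z_U$ which involve $\eta$ or have degree at least $2$ are divisible by $\delta^{10a}$. The matrix $\pi(z)$ sends them into $\delta^{9a}\mc T\otimes\widehat R_\wp$, which is contained in $\delta\Lambda\otimes\widehat R_\wp$.

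Thus $\mc F=\mc L+\mc E$, where $\mc E$ takes values in $\mfm\mc N$. By the same estimate,
$$\mu-\mu'\in\mfm^l\mc M\quad\text{implies}\quad\mc E(\mu)-\mc E(\mu')\in\mfm^{l+1}\mc N.$$
Since $\mc L(\mfm^l\mc M)=\mfm^l\mc N$ for all $l$, successive approximation yields $\mu\in\mc M$ with $\mc F(\mu)=0$. By Lemma~\ref{L:series}~$(a)$, we then have $z_P=z_U$ on every branch.
\end{proof}

\section{Laurent series fields in two variables}\label{S:main}

Fix $d,m\geq1$ and $n>d^m$. Let $\mathbf A$ be the affine space over $\qbar$ of forms of degree $d$ in $n$ variables, and let $\mc X\subseteq\pp^{n-1}\times\mathbf A$ be the universal zero locus.

\begin{prop}\label{P:strata}
The space $\mathbf A$ is the union of finitely many locally closed subvarieties $T$, each equipped with the following data:
\begin{enumerate}[$(i)$]
\item a linear map $\lambda:\mathbf A\to\af^M$ and a polynomial $\Delta$ on $\af^M$ which has no zero on $\lambda(T)$;
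\item a Tsen family $Z\subseteq\pp^N\times\pp^M$ of order $m$ which is smooth with rationally connected fibres over $\{\Delta\neq0\}\subseteq\af^M$;
\item a $T$-morphism $Z\times_{\pp^M}T\to\mc X\times_{\mathbf A}T$.
\end{enumerate}
\end{prop}
\begin{proof}
By noetherian induction, it suffices to find such data on a dense open part of a given irreducible closed subset $T\subseteq\mathbf A$. If $T$ is a point, the form has a zero over $\qbar$, and we take $M=1$, $\lambda=0$, $\Delta=1$ and $Z=\pp^1$. Otherwise let $M=\dim T$, and choose $\lambda$ such that $T\to\af^M$ is finite, say of degree $\nu$.

Over a dense open subset of $\af^M$ this morphism is \'etale, and the Weil restriction of $\mc X\times_{\mathbf A}T$ along it is projective. Let $W$ be the closure of this Weil restriction in some $\pp^{N'}\times\pp^M$. We show that $W$ is a Tsen family of order $m$.

In terms of a basis of $\qbar(T)$ over $\qbar(\af^M)$, the generic form on $T$ becomes a system of $\nu$ forms of degree $d$ in $\nu n$ variables. We may take their coefficients to be forms of some degree $b$ on $\pp^M$. Choose $C$ with $nC^m>(dC+b)^m$. Let $\gamma$ be generic of size $e$; by Corollary~\ref{C:mono} we may assume that $e_1\geq2$. A solution of size $Ce$ of the system at $\gamma$ has $\nu nC^me_1\cdots e_m$ unknown coefficients. They are subject to at most $\nu(dC+b)^me_1\cdots e_m$ homogeneous equations. Hence a nonzero solution exists.

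The fibre of $T\to\af^M$ over $\gamma$ is the spectrum of a field. This holds by Bertini's theorem when $\gamma$ is specialised to a general line, and hence it holds for generic $\gamma$. So the nonzero solution defines a point of the Weil restriction. By Remark~\ref{R:basic}, this is a lift of $\gamma$ of size $C'e$, with $C'$ independent of $e$.

Let $Z$ be a resolution of a minimal Tsen family contained in $W$. By Corollary~\ref{C:bir} and Theorem~\ref{T:minimal}, it satisfies $(ii)$ for a suitable $\Delta$. The adjunction map of the Weil restriction gives $(iii)$.
\end{proof}

\begin{thm}\label{T:RC}
Let $E$ be a field containing $\qbar$ and $X\subseteq\pp^{n-1}_E$ a hypersurface of degree $d$. There exist a smooth projective rationally connected $E$-variety $Z$ and a morphism $Z\to X$ such that $Z(F)\neq\emptyset$ for every tower $F$ of height $m$ containing $E$.
\end{thm}
\begin{proof}
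An equation $f$ of $X$ lies in $T(E)$ for one of the subvarieties $T$ of Proposition~\ref{P:strata}. Take the fibre over $\lambda(f)$ of the corresponding Tsen family, and apply Proposition~\ref{P:tower}.
\end{proof}

\begin{thm}\label{T:main}
Let $k$ be a finite extension of a tower of height $i$ and of characteristic $0$. Then $k\lau{x,y}$ is $C_{i+2}$.
\end{thm}
\begin{proof}
A finite extension of the field of coefficients induces a finite extension of Laurent series fields. By the theorem of Lang and Nagata, we may therefore assume that $k$ is a tower. Set $m=i+2$, $R=k\pow{x,y}$ and $K=k\lau{x,y}$. Let $f$ be a form of degree $d$ in $n>d^m$ variables over $K$. We may assume that its coefficients lie in $R$.

Choose $T$ as in Proposition~\ref{P:strata} with $f\in T(K)$, and let $\lambda$, $\Delta$ and $Z$ be the corresponding data. Then $h=\lambda(f)$ lies in $R^M$ and $\Delta(h)\neq0$. Let $c$ be given by Theorem~\ref{T:stable} for the restriction of $Z$ to $\{\Delta\neq0\}$.

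After a linear change of $x$ and $y$, the series $\Delta(h)$ is not divisible by $x$. Set $\delta=y\Delta(h)$. Weierstrass division by $\delta^c$ gives $h'\in k\pow{x}[y]^M$ with $h'\equiv h\bmod\delta^c$. Then $\Delta(h')$ and $\Delta(h)$ differ by a unit of $R$, so $\delta\in\Delta(h')R$.

The field $k\lau{x}(y)$ is a tower of height $m$ contained in $K$. By Proposition~\ref{P:tower}, the fibre $Z_{h'}$ has a point over it. By Theorem~\ref{T:stable}, we get $Z_h(K)\neq\emptyset$. The morphism in Proposition~\ref{P:strata}~$(iii)$ now yields a nontrivial zero of $f$ over $K$.
\end{proof}

\begin{cor}\label{C:hens}
Let $A$ be an excellent henselian local domain of dimension $2$ whose residue field is a finite extension of a tower of height $i$ and of characteristic $0$. Then every extension of transcendence degree $j$ of the fraction field of $A$ is $C_{i+j+2}$.
\end{cor}
\begin{proof}
By the theorems of Lang and Nagata, it suffices to treat the fraction field itself. We may replace $A$ by its normalisation. Then the completion $\widehat A$ is a domain, and it is finite over $k\pow{x,y}$, where $k$ is the residue field. By Theorem~\ref{T:main}, a form of degree $d$ in more than $d^{i+2}$ variables over $A$ has a nontrivial zero over $\widehat A$. By Artin approximation, which holds for $A$ by \cite{Pop86}, it has one over $A$.
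\end{proof}

\begin{ex}
The field $\cc(z_1,\dots,z_i)\lau{x,y}$ has Diophantine dimension exactly $i+2$. Indeed, it embeds into the field of iterated Laurent series in $z_1,\dots,z_i,x,y$. Over the latter, the diagonal form of degree $d$ whose coefficients are the $d^{i+2}$ monomials with all exponents less than $d$ has no nontrivial zero.
\end{ex}

\begin{ex}
Let $V$ be a complex variety of dimension $m\geq2$, and let $v\in V$ be a normal point of codimension $2$. By Corollary~\ref{C:hens}, the fraction field of the completed local ring of $V$ at $v$ is $C_m$. For points of codimension $1$ this is Greenberg's theorem.
\end{ex}

\begin{ex}
Let $k$ be as in Theorem~\ref{T:main}. Then every diagonal form of degree $d$ in more than $d^{i+3}$ variables over $k\lau{x,y,z}$ has a nontrivial zero. To see this, one argues as in \cite{CDLR82}. Every unit of $k\pow{x,y,z}$ is a constant times a $d$th power. So after a linear change of $x,y,z$, Weierstrass preparation allows us to take the coefficients in $k\pow{x,y}[z]$, and Corollary~\ref{C:hens} applies.
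\end{ex}

\section{Large positive characteristic}\label{S:p}

Sections~\ref{S:can} and \ref{S:min} use characteristic $0$ in an essential way. Proposition~\ref{P:tower} and Theorem~\ref{T:stable} do not.

\begin{thm}\label{T:p}
For $d\geq1$ and $i\in\nat$ there exists $p_0$ with the following property. If $k$ is a tower of height $i$ and of characteristic $p\geq p_0$, then every form of degree $d$ in more than $d^{i+2}$ variables over $k\lau{x,y}$ has a nontrivial zero.
\end{thm}
\begin{proof}
Set $m=i+2$. It suffices to consider forms in $n=d^m+1$ variables. The finitely many objects in Proposition~\ref{P:strata} are defined over a finitely generated subring $A$ of $\qbar$. After inverting a nonzero element of $A$, the subschemes $T$ still cover the space of forms and $\Delta$ has no zero on $\lambda(T)$. We may also assume that each $Z$ is smooth over $\{\Delta\neq0\}$ with separably rationally connected fibres, since this is an open condition \cite[IV.3.11]{Kol96}.

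Let $C$ be a constant for the Tsen family $Z$. For each size $e$, the $A$-scheme of pairs $(\xi,\gamma)$ of sizes $Ce$ and $e$ satisfying the equations of $Z$ is proper over the projective space of all $\gamma$. Its image contains the fibre of characteristic $0$, and so it is the whole space. Hence every reduction of $Z$ is a Tsen family of order $m$, with the same constant $C$. In particular, no further primes have to be excluded as $e$ grows.

For all large $p$ there is a homomorphism $A\to\overline{\mathbb F}_p$. We thus obtain data as in Proposition~\ref{P:strata} over $\overline{\mathbb F}_p$, with separably rationally connected fibres. With these data, the proof of Theorem~\ref{T:main} for towers applies unchanged.
\end{proof}

In Proposition~\ref{P:total} we chose a point in a closed subset of $H$, and this requires an algebraically closed field of constants. For this reason our method leaves the following case open.

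\begin{qu}
Is $\mathbb F_q\lau{x,y}$ a $C_3$ field?
\end{qu}

\end{document}
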